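\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Blow-up for the INLS with inverse-square potential]{Finite-time blow-up for the inhomogeneous NLS with inverse-square potential in the whole intercritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing equation
$$
i\partial_tu+\Delta u-\frac{a}{|x|^2}u+|x|^{-b}|u|^\alpha u=0
$$
in $\R^N$, where $0\le b<2$ and either $N\ge3$ and $a>-\frac{(N-2)^2}{4}$, or $N=2$ and $a=0$. For every mass-supercritical and energy-subcritical power, we prove that all $H^1$ solutions lying below the ground state in mass-energy and above it in mass-gradient blow up in finite time in both directions. No symmetry or spatial decay is assumed, and the lifespan is bounded in terms of the mass and the energy. For $a=b=0$, this extends the recent theorems of Yang and Liu-Yang from $0<s_c\le\frac12$ to $0<s_c<1$. The proof uses a virial weight built from the solution, one scale at a time, by a delay equation.
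\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the initial value problem for the focusing inhomogeneous nonlinear Schr\"odinger equation with inverse-square potential (INLS$_a$)
\begin{equation}\label{INLSa}
\begin{cases}
i\partial_tu-\mathcal L_au+|x|^{-b}|u|^\alpha u=0,\qquad t\in\R,\ x\in\R^N,\\
u(0)=u_0\in H^1(\R^N),
\end{cases}
\end{equation}
where $\mathcal L_a=-\Delta+\frac a{|x|^2}$. It contains the classical NLS ($a=b=0$), the NLS with inverse-square potential ($b=0$) and the inhomogeneous NLS ($a=0$). The scaling $u\mapsto\mu^{\frac{2-b}\alpha}u(\mu^2t,\mu x)$ preserves the equation and the $\dot H^{s_c}$ norm of the data, where $s_c=\frac N2-\frac{2-b}\alpha$. We work in the intercritical case $0<s_c<1$. More precisely, we always assume
\begin{equation}\label{range}
0\le b<2,\qquad \tfrac{4-2b}N<\alpha<\tfrac{4-2b}{N-2},\qquad
\begin{cases}a>-\frac{(N-2)^2}4&\text{if }N\ge3,\\ a=0&\text{if }N=2,\end{cases}
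\end{equation}
with no upper bound on $\alpha$ when $N=2$. Let $B=\frac{N\alpha+2b}2>2$ and
$$
K[u]=\|\sqrt{\mathcal L_a}u\|_{L^2}^2,\qquad U[u]=\frac1{\alpha+2}\int|x|^{-b}|u|^{\alpha+2}dx.
$$
By Hardy's inequality, $K[u]\sim\|\nabla u\|_{L^2}^2$. The mass, the energy and the virial functional are
$$
M[u]=\|u\|_{L^2}^2,\qquad E[u]=\tfrac12K[u]-U[u],\qquad P[u]=K[u]-BU[u],
$$
and the first two are conserved.

Set $\tau=\frac{1-s_c}{s_c}$, let $C_{GN}$ be the best constant in the Gagliardo-Nirenberg inequality
\begin{equation}\label{GN}
M[f]^\tau U[f]\le C_{GN}\big(M[f]^\tau K[f]\big)^{B/2},
\end{equation}
and define
$$
K_*=(BC_{GN})^{-\frac2{B-2}},\qquad E_*=\tfrac{B-2}{2B}K_*.
$$
When \eqref{GN} is attained by a ground state $Q$, the Pohozaev identities give $K_*=M[Q]^\tau K[Q]$ and $E_*=M[Q]^\tau E[Q]$. This is the case, for instance, if $b>0$ \cite{CG,Farah} or $a=b=0$. For $b=0$ and $a\neq0$, see \cite{KMVZ,LMM}. Campos-Guzm\'an \cite[Theorem 1.3]{CG} showed, for $N\ge3$ and $b>0$, that solutions with $M^\tau E<E_*$ and $M^\tau K<K_*$ are global. In the complementary case
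\begin{equation}\label{hyp}
M[u_0]^\tau E[u_0]<E_*,\qquad M[u_0]^\tau K[u_0]>K_*,
\end{equation}
they obtained finite-time blow-up provided that $u_0$ is radial or $|x|u_0\in L^2$.

Let us recall what is known without these two extra hypotheses, which go back to Ogawa-Tsutsumi \cite{OT} and Glassey \cite{Glassey}. For the 3D cubic NLS, Holmer-Roudenko \cite{HR} proved that a solution satisfying \eqref{hyp} either blows up in finite time or is unbounded in $H^1$ along a sequence of times tending to infinity. They conjectured that the first alternative always holds. The same alternative was obtained for other powers in \cite{AN,DWZ}. Very recently, Yang \cite{Yang} proved the conjecture, and Liu-Yang \cite{LY} extended his argument to $N\ge2$ and $0<s_c\le\frac12$. Their method is based on the mass carried by hyperplanes, which does not control the nonlinearity when $s_c>\frac12$ (see \cite[Remark 3.3]{LY}).

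When $b>0$, the decay of $|x|^{-b}$ can replace radial symmetry for small powers. In this way Bai-Li \cite{BL} obtained finite-time blow-up for $a=0$ and $\alpha\le\frac4N$ (see also Cardoso-Farah \cite{CF}), and Bai-Saanouni \cite{BS} treated $a\ge0$ under the same restriction on $\alpha$. To our knowledge, the problem has remained open for $b>0$ and $\alpha>\frac4N$, and also for the classical NLS with $\frac12<s_c<1$.

Our main result removes the extra hypotheses for all the parameters in \eqref{range}.

\begin{theorem}[Finite-time blow-up]\label{main}
Assume \eqref{range} and let $u_0\in H^1(\R^N)$ satisfy \eqref{hyp}. Then the solution of \eqref{INLSa} blows up in finite time in both directions. Its maximal interval of existence satisfies
$$
|I_{\max}|\le C\,M[u_0]^{1/s_c},
$$
where $C$ depends only on $N,a,b,\alpha$ and $M[u_0]^\tau E[u_0]$. In particular, this holds for every $u_0\ne0$ with $E[u_0]\le0$.
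\end{theorem}

The proof also gives an a priori bound at every energy level.

\begin{theorem}[A priori bound]\label{apriori}
Assume \eqref{range} and let $u$ be a solution of \eqref{INLSa} on $[0,\infty)$. Then
$$
\sup_{T\ge1}\int_T^{T+1}\frac{\|\nabla u(t)\|_{L^2}^2}{\log^6(2+\|\nabla u(t)\|_{L^2}^2)}\,dt\le C,
$$
where $C$ depends only on $N,a,b,\alpha$, $M[u_0]$ and $E[u_0]$. In particular, no solution satisfies $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to\infty$.
\end{theorem}

\begin{remark}
For $a=b=0$, Theorem \ref{main} proves the analogue of the Holmer-Roudenko conjecture for all $N\ge2$ and $0<s_c<1$. For example, in dimension three it adds the powers $2<\alpha<4$. We do not treat $N=1$ or the endpoints $s_c=0$ and $s_c=1$.
\end{remark}

As in \cite{Yang}, we use a bounded virial weight that depends on the solution, and we conclude with a Riccati-type inequality. For $\alpha\le\frac4{N-1}$, it is enough to adapt the weight of \cite{Yang,LY} to the singularities at the origin. The main contribution of this paper is a different construction for $\alpha>\frac4{N-1}$.

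Its starting point is the interaction Morawetz field of Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT}, with the kernel $x/|x|$ replaced by $x/|x|^\beta$, where $\beta=N-\frac4\alpha$. We decompose this field into scales, in the spirit of Dodson-Murphy \cite{DM}, and multiply each scale by a coefficient that depends on the density at much larger scales. The resulting field $h$ satisfies $\nabla h\le\mathrm{Id}$ everywhere and $\dv h>\frac4\alpha$ wherever the solution concentrates. These are the two inequalities needed to compare the virial derivative with the conserved energy. The margin in the second one is only logarithmic, so an error of size $\eps\|\nabla u\|_{L^2}^2$ is not affordable, however small $\eps$ is. The delay between scales is what allows us to absorb the errors without such a loss.

Section \ref{sec2} collects notation and preliminary lemmas. In Section \ref{sec3} we state the virial estimate and prove it for $\alpha\le\frac4{N-1}$. Section \ref{sec4} treats $\alpha>\frac4{N-1}$. Theorems \ref{main} and \ref{apriori} are deduced in Section \ref{sec5}.

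\section{Notation and Preliminaries}\label{sec2}

All constants may depend on $N,a,b,\alpha$. Those implicit in $\lesssim$ and $\sim$ depend on nothing else. We write $D^+$ for the upper right Dini derivative of a function $D$, and $g_r(x)=e^{-|x|^2/r^2}$.

By the energy method \cite{Caz,GS,OSY,Suzuki}, problem \eqref{INLSa} has a maximal solution $u\in C(I_{\max};H^1)\cap C^1(I_{\max};H^{-1})$. It is unique in $L^\infty_{\rm loc}H^1$, it conserves $M=M[u]$ and $E=E[u]$, and its $H^1$ norm tends to infinity at any finite endpoint of $I_{\max}$. We assume $M>0$ and set
$$
\rho=|u|^2,\qquad j=\Im(\bar u\nabla u),\qquad \Pi=\tfrac1{\alpha+2}|x|^{-b}|u|^{\alpha+2},\qquad Z=2+\|\nabla u\|_{L^2}^2.
$$
Then $\partial_t\rho=-2\dv j$, and
\begin{equation}\label{ident}
U=\int\Pi=\tfrac12K-E,\qquad 2P=4E-(2B-4)U=2BE-(B-2)K.
\end{equation}
The usual Gagliardo-Nirenberg inequality gives
\begin{equation}\label{far}
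\int_{|x|>R}\Pi\le C_MR^{-b}Z^{N\alpha/4}.
\end{equation}
Fix $\varsigma>0$ such that $\alpha+\varsigma$ still satisfies \eqref{range}, and let $p_0=(\alpha+2+\varsigma)/\varsigma$. Since $\int\Pi|u|^\varsigma\le C_MZ^{(\alpha+2+\varsigma)/2}$, we have
\begin{equation}\label{high}
\int_{|u|>A}\Pi\le C_MA^{-\varsigma/2}\qquad\text{whenever }A\ge Z^{p_0}.
\end{equation}

\subsection{Maximal function estimates}
Let $\mathcal M$ be the Hardy-Littlewood maximal operator, $p=\frac{2N}{N+2}\in[1,2)$ and $\G=(\mathcal M|\nabla u|^p)^{1/p}$.

\begin{lemma}\label{poincare}
There is $C_0=C_0(N)$ such that the following holds for almost every $x$, with $\ell(x)=\frac{|u(x)|}{2C_0\G(x)}$. If $0<r\le\ell(x)$ and $1\le i\le3$, then
$$
g_r*\rho(x)\sim r^N|u(x)|^2,\qquad r^i|\nabla^ig_r*\rho(x)|\lesssim\frac r{\ell(x)}\,r^N|u(x)|^2.
$$
\end{lemma}

\begin{proof}
Let $x$ be a Lebesgue point of $u$. Applying the Sobolev-Poincar\'e inequality on the balls $B(x,2^{-k}r)$, $k\ge0$, and telescoping, we get $\int_{B(x,r)}|u-u(x)|^2\lesssim r^{N+2}\G(x)^2$ for all $r>0$. Summing over dyadic annuli gives
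$$
\Big(\pi^{-N/2}r^{-N}\int g_r(x-y)|u(y)-u(x)|^2dy\Big)^{1/2}\le C_0r\G(x).
$$
The first claim follows by the triangle inequality. For the second, use $\int\nabla^ig_r=0$, $r^i|\nabla^ig_r|\lesssim g_{2r}$ and $|\rho(y)-\rho(x)|\le|u(y)-u(x)|^2+2|u(x)||u(y)-u(x)|$.
\end{proof}

\begin{lemma}\label{muck}
There is $\eps_0=\eps_0(N)>0$ such that, if $\Omega>0$ and $\|\log\Omega\|_{BMO}\le\eps_0$, then $\int\Omega\G^2\lesssim\int\Omega|\nabla u|^2$. In particular, $\int\G^2\lesssim Z$.
\end{lemma}

\begin{proof}
By the John-Nirenberg inequality, $\Omega$ is an $A_{2/p}$ weight whose constant is bounded in terms of $N$. Muckenhoupt's theorem then bounds $\mathcal M$ on $L^{2/p}(\Omega\,dx)$. See \cite[Chapters IV and V]{Stein}.
\end{proof}

\subsection{Virial identity}
We need the identity for vector fields that are not gradients. For $H:\R^N\to\R^N$, let
\begin{equation}\label{V}
\begin{split}
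\mathcal V[H]={}&2\Re\sum_{i,k}\int\partial_iH_k\,\partial_iu\,\partial_k\bar u+\frac12\int\nabla\dv H\cdot\nabla\rho+2a\int\frac{x\cdot H}{|x|^4}\rho\\
&-\int\Big(\alpha\dv H+2b\frac{x\cdot H}{|x|^2}\Big)\Pi.
\end{split}
\end{equation}

\begin{lemma}\label{virial}
Let $H$ be independent of time, bounded together with all its derivatives, and equal to a multiple of $x$ near the origin. Then $\frac d{dt}\int H\cdot j=\mathcal V[H]$.
\end{lemma}

\begin{proof}
The formal computation is the usual one, so we only justify it in $H^1$. Fix $t_0$ and replace the nonlinearity by $F_\nu(u)=\min\{|x|^{-b}|u|^\alpha,\nu\}u$. The energy method gives solutions $u_\nu$ with $u_\nu(t_0)=u(t_0)$, bounded in $H^1$ on a neighborhood of $t_0$ independent of $\nu$. Their weak limits as $\nu\to\infty$ solve the original equation, and so they equal $u$ by uniqueness. Conservation of mass and energy then gives $u_\nu(t)\to u(t)$ in $H^1$. By dominated convergence in the time-integrated identity, it suffices to prove the corresponding identity for $f=u_\nu$.

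Let $\Phi_s$ be the flow of $H$ and $T_sf=|\det\nabla\Phi_s|^{1/2}f\circ\Phi_s$. This is a unitary group on $L^2$, strongly continuous on $H^1$, with generator $H\cdot\nabla+\frac12\dv H$. Put $\mathcal Q_s(f_1,f_2)=\Re\langle\mathcal L_aT_sf_1,T_sf_2\rangle$. The equation gives
$$
\frac d{dt}\Im\int\bar f\,T_sf=(\mathcal Q_s-\mathcal Q_0)(T_{-s}f,f)-\Re\langle F_\nu(f),(T_s-T_{-s})f\rangle.
$$
Integrate in $t$, divide by $s$ and let $s\to0$. A change of variables and Hardy's inequality show that $\mathcal Q_s$ is $C^1$ in $s$ as a bounded form on $H^1$. Its derivative at $0$ gives the first line of \eqref{V}. Since $F_\nu(f)\in L^2$, the last term converges to $-\Re\langle F_\nu(f),2H\cdot\nabla f+f\dv H\rangle$. An integration by parts turns this into the truncated version of the second line.
\end{proof}

\section{The virial estimate}\label{sec3}

Both theorems follow from the next result.

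\begin{proposition}\label{key}
Assume \eqref{range}. Given $M>0$, $E\in\R$ and $\eta>0$, there exist $c,C,Z_0>0$ with the following property. For every solution with mass $M$ and energy $E$ on a compact interval $I$, there is a continuous function $D:I\to\R$ such that $|D|\le CZ^{1/2}$ and
$$
D^+\le\begin{cases}2P+\eta Z&\text{when }Z\le Z_0,\\ -cZ/\log^6Z&\text{when }Z>Z_0.\end{cases}
$$
\end{proposition}

In this section we prove it for $\alpha\le\frac4{N-1}$. We use Yang's one-dimensional multiplier \cite{Yang}, in the form given by Liu-Yang.

\begin{lemma}\label{LY}
Let $0\le f\in H^1(\R)$, $f\ne0$, and $F(z)=\int_{-\infty}^zf^2$. Let $0<\vartheta_0<\vartheta_1$ satisfy $J:=\log(\vartheta_1/\vartheta_0)>1$. Denote by $G_\vartheta$ the $L^2$ projection of $F/\vartheta$ onto the closed convex set $\{v\in F/\vartheta+L^2(\R):v'\le1\}$, and let $G=J^{-1}\int_{\vartheta_0}^{\vartheta_1}G_\vartheta\frac{d\vartheta}\vartheta$. Then $G'\in H^1(\R)$ and
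\begin{gather*}
0\le G\le\|f\|_{L^2}^2/\vartheta_0,\qquad0\le G'\le1,\qquad G'=1\ \text{ on }\{f^2\ge\vartheta_1\},\\
\int|G''(f^2)'|\lesssim J^{-1}\|f'\|_{L^2}^2,\qquad\|G''\|_{L^2}\le C_{\vartheta_0,\vartheta_1}(1+\|f\|_{L^\infty})\|f'\|_{L^2}.
\end{gather*}
\end{lemma}

\begin{proof}
See \cite[Lemmas 2.1--2.3 and (2.8)--(2.10)]{LY}.
\end{proof}

The singular coefficients require a field equal to $x$ near the origin. We achieve this by symmetrizing the density and adding a fixed one.

\begin{proof}[\bf Proof of Proposition \ref{key} for $\alpha\le\frac4{N-1}$]
Let $\vartheta_1\le1\le R$ and $\phi(z)=\sqrt{\vartheta_1}\phi_1(z/R)$, where $\phi_1$ is an even bump function equal to $1$ on $[-1,1]$. Fix $k\in\{1,\dots,N\}$, and let $\varrho(z)$ and $\mathsf j(z)$ be the integrals of $\rho$ and $j_k$ over the hyperplane $\{x_k=z\}$. We apply Lemma \ref{LY} with
$$
f(z)^2=\varrho(z)+\varrho(-z)+\phi(z)^2,
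$$
for which $\|f'\|_{L^2}^2+\|f\|_{L^\infty}^2\le C_MZ$. Since $f$ is even, uniqueness of the projection gives $G_\vartheta(z)+G_\vartheta(-z)=\|f\|_{L^2}^2/\vartheta$. Hence $G(0)$ does not depend on $t$, and $h_k=G-G(0)$ is odd and equals $z$ on $[-R,R]$. Define
$$
H=(h_1(x_1),\dots,h_N(x_N)),\qquad D=\int H\cdot j.
$$
Then $|D|\le C_{M,R,\vartheta_0}Z^{1/2}$ and $0\le x\cdot H\le|x|^2$, and $H=x$ for $|x|\le R$.

We have $\mathsf j\in C(I;L^1\cap L^2(\R))$ and $\partial_tF=-2(\mathsf j(z)-\mathsf j(-z))$. Thus the convex sets in Lemma \ref{LY} do not depend on $t$. Projections are monotone and $1$-Lipschitz, so the increments between times $t$ and $t+s$ satisfy $\langle\Delta h_k,\Delta F\rangle\ge0$ and $\|\Delta h_k\|_{L^2}=O(s)$. In particular, $D$ is continuous. As $\Delta h_k$ is odd,
$$
\int\Delta h_k\,\mathsf j(t+s)\,dz=-\frac1{4s}\langle\Delta h_k,\Delta F\rangle+o(s)\le o(s)\qquad(s\downarrow0).
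$$
Lemma \ref{virial} extends to the frozen field $H(t)$ by mollification. Therefore $D^+\le\mathcal V[H]$.

By parity and Lemma \ref{LY},
$$
2\Big|\int h_k''\varrho'\Big|=\Big|\int G''(f^2-\phi^2)'\Big|\le\big(C_MJ^{-1}+C_{M,\vartheta_0,\vartheta_1}R^{-1/2}\big)Z.
$$
Where $h_k'<1$, we have $\varrho<\vartheta_1$ and $|x|\ge1$. Since $\frac{(N-1)\alpha}4\le1$, the Gagliardo-Nirenberg inequality in $\R^{N-1}$ bounds the integral of $|u|^{\alpha+2}$ over $\{x_k=z\}$ by $C\varrho(z)^{\alpha/2}\int_{x_k=z}(|u|^2+|\nabla u|^2)$. It follows that $\int(1-h_k')\Pi\le C_M\vartheta_1^{\alpha/2}Z$. Given a small $\kappa\in(0,\eta/2)$, we can thus choose $\vartheta_1$ and then $\vartheta_0$ so that, for all large $R$,
\begin{equation}\label{low}
D^+\le2P+\kappa Z+2b\int_{|x|>R}\Pi.
\end{equation}

If $\alpha>\frac4N$, the right-hand side is at most $N\alpha E-\frac{N\alpha-4}2K+\kappa Z$. If $\alpha\le\frac4N$, then $b>0$, and by \eqref{ident} and \eqref{far} it is at most $2BE-(B-2)K+2\kappa Z$ for large $R$. In both cases $D^+\le-cZ$ for $Z>Z_0$, with $Z_0$ independent of $R$. Finally, by \eqref{far} we may increase $R$ so that the last term in \eqref{low} is at most $\kappa Z$ when $Z\le Z_0$.
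\end{proof}

\section{The virial estimate for \texorpdfstring{$\alpha>\frac4{N-1}$}{large powers}}\label{sec4}

In this section $\alpha>\frac4{N-1}$, so that
$$
\beta:=N-\tfrac4\alpha\in(1,2),\qquad\gamma:=\tfrac{2-\beta}4\in(0,\tfrac14).
$$
We choose, in this order, a small $\kappa>0$, a large delay $m=m(\kappa)\ge1$ and a large amplitude $L$, depending on $\kappa$, $M$ and $E$. We then set
$$
\eps=(\log L)^{-2},\qquad\lambda=e^{-1/\eps^3},\qquad\eps_1=2e^{3m+3/\gamma}\eps.
$$
Thus $\eps_1$ is as small as we wish in terms of $\kappa$. A radius $R$ and a cutoff $S$ will be chosen last. We stress that the constants in $\lesssim$ are independent of all these parameters.

\subsection{Construction of the weight}
We index scales by $\sigma\in\R$ and write $r=e^{-\sigma}$. A prime denotes $\partial_\sigma$, and $f_-(\sigma)=f(\sigma-1)$. The variables $(t,x)$ are usually omitted. Define
$$
n=r^{-\beta}g_r*\rho,\qquad v=r^{-\beta}(xg_r)*\rho=-\tfrac{r^2}2\nabla n,\qquad\Lambda(\sigma)=\Big(\lambda^2+\int_{-\infty}^\sigma n^2\Big)^{1/2}.
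$$
Direct differentiation gives, for $\xi\in\R^N$,
\begin{equation}\label{nv}
\xi\cdot(\nabla v)\xi\le n|\xi|^2,\qquad\dv v=(N-\beta)n+n',\qquad n'\le\beta n.
\end{equation}
The last inequality implies $n\le2\Lambda$. Moreover, $0<n\le Me^{\beta\sigma}$ and
\begin{equation}\label{gauss}
r^i|\nabla^in|\lesssim n_-\qquad(0\le i\le3).
\end{equation}

For each $(t,x)$, we define positive functions $w$ and $\omega$ of $\sigma$ by the system
\begin{equation}\label{system}
\begin{split}
\log w(\sigma)&=\gamma\int_0^\infty e^{-\gamma l}\log z(\sigma-m-l)\,dl,\qquad z:=\frac{\eps\omega}\Lambda,\\
\omega(\sigma)&=1-\theta(\sigma)-\kappa\Gamma(\sigma),
\end{split}
\end{equation}
where
$$
q=-\frac{w'}w,\qquad\theta(\sigma)=\int_{-\infty}^\sigma wn,\qquad\Gamma(\sigma)=\int_{-\infty}^\sigma wqn.
$$
Our weight is
$$
h=\int_{-\infty}^Swv\,d\sigma,\qquad\text{and we put}\qquad\Omega=\omega(S),\quad\Gamma_S=\Gamma(S).
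$$
One may think of $\omega$ as the part of the allowance $\nabla h\le\mathrm{Id}$ left unused by the larger scales. The factor $\eps/\Lambda$ forces it to be used slowly, and $\Gamma$ is the extra divergence produced by the decrease of $w$.

It is convenient to introduce
$$
\mu=-\frac{\omega'}\omega=\frac{wn(1+\kappa q)}\omega,\qquad\delta=-\frac{z'}z=\mu+\frac{n^2}{2\Lambda^2}.
$$
The first equation in \eqref{system} gives
\begin{equation}\label{q}
q(\sigma)=\gamma\big(\log w(\sigma)-\log z(\sigma-m)\big)=\gamma\int_0^\infty e^{-\gamma l}\delta(\sigma-m-l)\,dl.
\end{equation}

\begin{lemma}\label{exist}
The system \eqref{system} has a solution on $\R$, and $h$ is $C^1$ in $t$ with values in $C^k_b(\R^N)$ for every $k$. Moreover,
\begin{equation}\label{bounds}
\eps\frac n\Lambda\le\mu\le\eps_1\frac n\Lambda\le2\eps_1,\qquad0<\delta,q\le3,\qquad w\le\frac\eps\lambda,\qquad\tfrac12\omega\mu\le wn\le\omega\mu.
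\end{equation}
Each of the functions $f=n,\ \mu/n,\ \delta/n,\ \delta,\ q$ satisfies
\begin{equation}\label{shift}
f(\sigma)\lesssim f(\sigma-l)\qquad(0\le l\le1).
\end{equation}
Finally, $q_-\lesssim q$ and
\begin{equation}\label{absorb}
\int_{-\infty}^Swqn_-\,d\sigma\lesssim\Gamma_S.
\end{equation}
\end{lemma}

\begin{proof}
Write the system as $\log\omega(\sigma)=-\int_{-\infty}^\sigma\omega^{-1}wn(1+\kappa q)$. By \eqref{system} and the first identity in \eqref{q}, $\log w$ and $q$ are bounded affine functions of $\log\omega$. Since $n\le Me^{\beta\sigma}$, the right-hand side is a contraction on the unit ball of $C_b((-\infty,\sigma_*])$ for some $\sigma_*$ independent of $(t,x)$. For $\sigma_*$ sufficiently negative, the fixed point satisfies $|q|\le1$ and $0<\mu<1$.

The values of $\omega$ up to $\sigma$ determine $w$ and $q$ up to $\sigma+m$. Hence the solution extends, by integration in steps of length $m$, as long as $\omega>0$. While $0\le\mu\le1$, we have $0<\delta,q\le3$, and so $z\le w\le e^{3m+3/\gamma}z$ by \eqref{q}. This gives \eqref{bounds}. As $2\eps_1<1$, a continuity argument shows that the solution is global and that \eqref{bounds} always holds.

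The fixed point and each step depend smoothly on $n$. Thus $\log w$, $\log\omega$ and $q$ are $C^1$ in $t$ with values in $C_b^k$, uniformly for $\sigma\le S$. The same regularity follows for $h$, because $|v|\le Mr^{1-\beta}$ and $\beta>1$, and the derivatives of $v$ decay faster as $r\to\infty$.

For $n$, \eqref{shift} follows from \eqref{nv}. For $\mu/n\sim w/\omega$, it holds because $w$ decreases and $\mu\le1$. For $\delta/n=\mu/n+n/(2\Lambda^2)$ we also use that $\Lambda$ increases. It then follows for $\delta$, and for $q$ by \eqref{q}, which also gives $q_-\le e^\gamma q$. Lastly, $wqn_-\lesssim(wqn)_-$ yields \eqref{absorb}.
\end{proof}

The next lemma shows the purpose of the delay: $w$ varies much more slowly in space than in scale.

\begin{lemma}\label{deriv}
We have
\begin{gather}
|\partial_t\log w(\sigma)|\le2\int_0^\infty e^{\gamma l}\Big(\delta\frac{|\partial_tn|}n\Big)(\sigma-m-l)\,dl,\label{dt}\\
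|\nabla\log w|+|\nabla q|\lesssim e^{-m}\frac qr,\qquad|\nabla\log\omega|\lesssim\frac{\eps_1}r,\qquad|\nabla^2w|\lesssim\frac w{r^2}.\label{dx}
\end{gather}
\end{lemma}

\begin{proof}
Let $\partial$ be $\partial_t$ or $\partial_{x_i}$, and set
$$
X(\sigma)=\int_{-\infty}^\sigma\Big(|\partial\mu|+\frac{n|\partial n|}{\Lambda^2}\Big).
$$
Then $|\partial\log\omega|$ and $|\partial\log z|$ are at most $X(\sigma)$, while $|\partial\log w|$ and $|\partial q|$ are at most $X(\sigma-m)$. Hence $|\partial\mu|\le\mu(3X+|\partial n|/n)$. Taking $6\eps_1\le\gamma$, we get $X'\le\gamma X+2\delta|\partial n|/n$. Since $X=O(e^{\beta\sigma})$ as $\sigma\to-\infty$, Gronwall's lemma gives
$$
X(\sigma)\le2\int_0^\infty e^{\gamma l}\Big(\delta\frac{|\partial n|}n\Big)(\sigma-l)\,dl.
$$
This proves \eqref{dt}.

For a spatial derivative, \eqref{gauss} and \eqref{shift} give $\delta|\partial n|/n\lesssim\delta_-/r$. Therefore $X\lesssim1/r$ and, since $1-\gamma\ge\gamma$,
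$$
X(\sigma-m)\lesssim\frac{e^{-m}}r\int_0^\infty e^{-\gamma l}\delta(\sigma-1-m-l)\,dl\lesssim e^{-m}\frac{q_-}r\lesssim e^{-m}\frac qr.
$$
In the same way, $\mu|\nabla^in|/n\lesssim\mu_-r^{-i}\lesssim\eps_1r^{-i}$. So $|\nabla\mu|\lesssim\eps_1/r$, which integrates to the bound on $\nabla\log\omega$.

Finally, let $Y(\sigma)=\int_{-\infty}^\sigma|\nabla^2\mu|$. By \eqref{gauss}, $|\nabla^i\Lambda^2|\lesssim r^{-i}\Lambda^2$ for $i=1,2$. Thus the second derivatives of $\log\omega$, $\log w$ and $q$ are $\lesssim Y+r^{-2}$. Differentiating $\mu$ twice, we obtain $Y'\lesssim\eps_1(Y+r^{-2})$. As $Y=O(e^{\beta\sigma})$ at $-\infty$ and $\eps_1$ is small, Gronwall's lemma gives $Y\lesssim r^{-2}$.
\end{proof}

\subsection{Estimates at a fixed time}

\begin{lemma}\label{first}
We have $|h|\le C_{M,L}$ and $|\nabla h|\lesssim1$, uniformly in $S$. Moreover,
\begin{gather}
\xi\cdot(\nabla h)\xi\le\big(1-\Omega-\tfrac\kappa2\Gamma_S\big)|\xi|^2,\label{hess}\\
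\dv h\ge(N-\beta)\theta(S)+(1-\kappa)\Gamma_S\ge\tfrac4\alpha(1-\Omega).\label{div}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{gauss} and $w\le w_-$,
$$
|h|\lesssim\int_{-\infty}^Srwn\,d\sigma\le\theta(S)+\frac{\eps M}{\lambda(\beta-1)}.
$$
Similarly, using \eqref{dx}, $|\nabla h|\lesssim\theta(S)\le1$. By \eqref{dx} and \eqref{absorb},
$$
\int_{-\infty}^S|\nabla w||v|\,d\sigma\le Ce^{-m}\Gamma_S\le\tfrac\kappa2\Gamma_S
$$
for $m$ large. Now \eqref{hess} follows from \eqref{nv} and $\theta(S)=1-\Omega-\kappa\Gamma_S$. So does \eqref{div}, once we integrate by parts:
\begin{equation}\label{parts}
\int_{-\infty}^\sigma wn'=\Gamma(\sigma)+w(\sigma)n(\sigma).
\end{equation}
\end{proof}

Next we control the terms involving second derivatives of $h$. It is essential that the weight $\Omega$ appears on the right-hand side.

\begin{lemma}\label{second}
We have
$$
\int\Omega\G^2\lesssim\int\Omega|\nabla u|^2\qquad\text{and}\qquad\int|\nabla^2h||\nabla\rho|\lesssim\eps_1\int\Omega|\nabla u|^2.
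$$
\end{lemma}

\begin{proof}
By Lemma \ref{muck}, the first bound follows from $\|\log\Omega\|_{BMO}\lesssim\eps_1$, which we now prove. Let $\mathsf B$ be a ball of radius $r_0=e^{-\sigma_0}$. By \eqref{dx}, the oscillation of $\log\omega(\min\{\sigma_0,S\})$ on $\mathsf B$ is $\lesssim\eps_1$. It remains to bound the mean of $\int_{\sigma_0}^\infty\mu$ over $\mathsf B$. For $r\le r_0$ and $x,\tilde x\in\mathsf B$, we have $g_r(x-y)\lesssim g_{\sqrt2r}(x-y)g_{2r_0}(\tilde x-y)$. Hence
$$
\frac1{|\mathsf B|}\int_{\mathsf B}n(\sigma,x)\,dx\lesssim\Big(\frac r{r_0}\Big)^{N-\beta}\inf_{\mathsf B}n(\sigma_0-1)\lesssim\Big(\frac r{r_0}\Big)^{N-\beta}\inf_{\mathsf B}\Lambda(\sigma).
$$
By \eqref{bounds}, the mean of $\mu(\sigma)$ over $\mathsf B$ is $\lesssim\eps_1(r/r_0)^{N-\beta}$. Integrating over $\sigma\ge\sigma_0$ proves the claim.

For the second bound, fix a point where $\ell=\ell(x)>0$ and Lemma \ref{poincare} applies. If $r\le\ell$, then $n\sim r^{N-\beta}|u|^2$ and $\Lambda\gtrsim\ell^{N-\beta}|u|^2$. Together with \eqref{bounds}, this gives, for $\sigma\le S$,
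$$
\mu\lesssim\eps_1\min\{1,r/\ell\}^{N-\beta},\qquad\omega(\sigma)=\Omega\exp\Big(\int_\sigma^S\mu\Big)\lesssim\Omega\max\{1,r/\ell\}^{1/2}.
$$
By \eqref{dx}, \eqref{gauss} and Lemma \ref{poincare},
$$
|\nabla^2(wv)|\lesssim w\sum_{i=1}^3r^{i-1}|\nabla^in|\lesssim\frac{wn_-}{\max\{r,\ell\}}\le\frac{(\omega\mu)_-}{\max\{r,\ell\}}.
$$
Integrating in $\sigma$, we get $|\nabla^2h|\lesssim\eps_1\Omega/\ell$. Thus $|\nabla^2h||\nabla\rho|\lesssim\eps_1\Omega\G|\nabla u|$ almost everywhere, and we conclude by Cauchy-Schwarz and the first bound.
\end{proof}

We now show that $\dv h$ exceeds $\frac4\alpha$ on the concentration set
$$
\mathcal B=\{x:\ |u(x)|^{\alpha+2}>\kappa^2\G(x)^2\}.
$$

\begin{lemma}\label{conc}
Let $L_S=(\kappa e^S/(2C_0))^{2/\alpha}$. For almost every $x\in\mathcal B$ with $|u(x)|\le L_S$,
$$
\alpha\dv h-4\ge\frac{c_\kappa}{\log^6(L+|u|)},
$$
where $c_\kappa>0$ is independent of $L$ and $S$. If in addition $|u(x)|\le L$, then $\dv h\ge N-C\kappa$, with $C=C(N)$.
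\end{lemma}

\begin{proof}
Let $r_1=e^{-\sigma_1}=\kappa|u|^{-\alpha/2}/(2C_0)$. Then $r_1\le\ell$, $\sigma_1\le S$ and $\sigma_1\le C_\kappa\log(2+|u|)$. Since $N-\beta=\frac4\alpha$, Lemma \ref{poincare} gives
$$
n(\sigma_1)\sim r_1^{4/\alpha}|u|^2\sim\kappa^{4/\alpha}.
$$
Write $\omega_1,\theta_1,\Gamma_1$ for the values at $\sigma_1$. By \eqref{parts} and \eqref{nv}, $\Gamma_1\le\beta\theta_1\le2$. Iterating \eqref{shift} in \eqref{q}, and recalling that $m=m(\kappa)$, we find $q\ge c_\kappa\delta\ge c_\kappa\mu$. Hence
\begin{equation}\label{gain}
\Gamma_1\ge c_\kappa\int_{-\infty}^{\sigma_1}\omega\mu^2.
\end{equation}
By \eqref{bounds} and the choice of $\lambda$, for $L$ large,
$$
\int_{-\infty}^{\sigma_1}\mu^2\ge\eps^2\int_{-\infty}^{\sigma_1}\frac{n^2}{\Lambda^2}=2\eps^2\log\frac{\Lambda(\sigma_1)}\lambda\ge\frac1\eps.
$$
Thus $\omega_1\le\kappa\Gamma_1$ for $L$ large, and so $\theta_1\ge1-2\kappa\Gamma_1$. Since $\theta$ and $\Gamma$ increase, \eqref{div} yields
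\begin{equation}\label{div2}
\dv h\ge N-\beta+(1-2N\kappa)\Gamma_1.
\end{equation}

It remains to bound $\Gamma_1$ from below. We have $\omega_1\le2\kappa\le\frac14$, whereas $1-\omega(\log\lambda)\le2\eps M\lambda^{\beta-1}\le\frac12$. Since $\omega\mu^2=4((\sqrt\omega)')^2$, Cauchy-Schwarz on $[\log\lambda,\sigma_1]$ and \eqref{gain} give
$$
\Gamma_1\ge\frac{c_\kappa}{\sigma_1-\log\lambda}=\frac{c_\kappa}{\sigma_1+\log^6L}.
$$
This proves the first claim.

Now let $|u|\le L$. Write $n'=(\beta-d)n$, where $d=-(\log g_r*\rho)'\ge0$. Then
$$
\int_{-\infty}^{\sigma_1}d=\log\frac M{r_1^\beta n(\sigma_1)}\le C_{\kappa,M}\log L.
$$
Using \eqref{parts}, $wn\le2\eps_1=C_\kappa(\log L)^{-2}$ and $\theta_1\ge1-4\kappa$, we get
$$
\Gamma_1\ge\beta\theta_1-2\eps_1(1+C_{\kappa,M}\log L)\ge\beta-9\kappa
$$
for $L$ large. The second claim follows from \eqref{div2}.
\end{proof}

\subsection{The time derivative of the weight}
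Near the origin we shall replace $h$ by a fixed field. Take a smooth $\Psi:\R\to(0,1]$ such that $\Psi=1$ on $(-\infty,0]$, $0\le-\frac{d\Psi}{ds}\le\min\{\kappa,\Psi\}$, and $e^s\Psi(s)$ is constant for large $s$. For $R\ge1$, set
$$
\psi(x)=\Psi\big(\log(|x|/R)\big),\qquad\chi=\sqrt{1-\psi}.
$$
Then $\psi$ is comparable to $R/(R+|x|)$, with constants depending on $\kappa$. Also, $\sqrt{1-\Psi}$ is Lipschitz, because $1-\Psi$ is nonnegative and has a bounded second derivative. Consequently,
\begin{equation}\label{cut}
|\nabla^i\psi|\le\frac{C_\kappa\psi}{(R+|x|)^i}\quad(1\le i\le3),\qquad|\chi(x)-\chi(y)|\le\frac{C_\kappa|x-y|}{R+|x|}.
\end{equation}
From now on, the constant in $O(R^{-1})$ may depend on $\kappa,L,M$, but not on $R$, $S$ or the solution.

\begin{lemma}\label{time}
We have
$$
\int\chi^2\partial_th\cdot j\le\kappa\int\chi^2\Gamma_S|\nabla u|^2+O(R^{-1})\int\psi|\nabla u|^2.
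$$
\end{lemma}

\begin{proof}
Let $\zeta=\chi\sqrt w$ and $\mathcal Y=\int\chi^2\Gamma_S|\nabla u|^2$. The left-hand side equals $I_1+I_2$, where
$$
I_1=\int_{-\infty}^S\!\int\zeta^2\partial_tv\cdot j\,dx\,d\sigma,\qquad I_2=\int_{-\infty}^S\!\int\zeta^2(\partial_t\log w)\,v\cdot j\,dx\,d\sigma.
$$
Recall that $g_r=c_Nr^{-N}g_{r/\sqrt2}*g_{r/\sqrt2}$. Put $F=\dv\big(g_{r/\sqrt2}*(\zeta j)\big)$ and
\begin{align*}
\mathcal A(\sigma)&=-r^{2-\beta}\iint(\zeta j)(x)\cdot\nabla^2g_r(x-y)(\zeta j)(y)\,dx\,dy=c_Nr^{2-\beta-N}\int F^2,\\
\mathcal C(\sigma)&=r^{-\beta}\iint(\zeta(x)-\zeta(y))^2g_{2r}(x-y)\rho(y)|\nabla u(x)|^2\,dx\,dy.
\end{align*}

\noindent{\bf Step 1: the commutator.} By \eqref{dx}, $|\nabla\sqrt w|\lesssim e^{-m}q\sqrt w/r$ and $|\nabla\log(q\sqrt w)|\lesssim1/r$. Since $q\le3$, it follows that
$$
(\zeta(x)-\zeta(y))^2\lesssim e^{-2m}(\chi^2wq)(x)\,e^{C|x-y|/r}+\frac\eps\lambda|\chi(x)-\chi(y)|^2.
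$$
For the first term, use $e^{C|x|/r}g_{2r}(x)\lesssim g_{er}(x)$ and \eqref{absorb}. For the second, note that $\int_\R r^{-\beta}g_{2r}(x-y)\,d\sigma=C|x-y|^{-\beta}$. By \eqref{cut} and $1<\beta<2$,
$$
\frac{|\chi(x)-\chi(y)|^2}{|x-y|^\beta}\le\frac{C_\kappa}{(R+|x|)^\beta}\le\frac{C_\kappa\psi(x)}R.
$$
We obtain
\begin{equation}\label{comm}
\int_{-\infty}^S\mathcal C\,d\sigma\le Ce^{-2m}\mathcal Y+O(R^{-1})\int\psi|\nabla u|^2.
\end{equation}

\noindent{\bf Step 2: the term $I_1$.} The continuity equation gives
$$
\partial_tn=-2r^{-\beta}\dv(g_r*j),\qquad\partial_tv=r^{2-\beta}(\nabla^2g_r)*j.
$$
Symmetrizing in $x$ and $y$, we may replace $\zeta(x)^2$ in $I_1$ by $\zeta(x)\zeta(y)+\frac12(\zeta(x)-\zeta(y))^2$. Since $r^2|\nabla^2g_r|\lesssim g_{2r}$ and $2|j(x)||j(y)|\le\rho(y)|\nabla u(x)|^2+\rho(x)|\nabla u(y)|^2$, we get
\begin{equation}\label{I1}
I_1\le\int_{-\infty}^S(-\mathcal A+C\mathcal C)\,d\sigma.
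\end{equation}

\noindent{\bf Step 3: control of $\partial_tn$.} We claim that
\begin{equation}\label{nt}
r^2\int\zeta^2\frac{|\partial_tn|^2}n\rho\,dx\lesssim\mathcal A+\mathcal C.
\end{equation}
Indeed,
$$
-\tfrac12r^\beta(\zeta\partial_tn)(x)=c_Nr^{-N}g_{r/\sqrt2}*F(x)+\int(\zeta(x)-\zeta(y))\nabla g_r(x-y)\cdot j(y)\,dy.
$$
By Cauchy-Schwarz, the square of the last integral is at most
$$
g_r*\rho(x)\int(\zeta(x)-\zeta(y))^2\frac{|\nabla g_r|^2}{g_r}(x-y)|\nabla u(y)|^2dy,
$$
so its contribution to \eqref{nt} is $\lesssim\mathcal C$. The square of the first term is $\lesssim r^{-N}g_{r/\sqrt2}*F^2$, so its contribution is
$$
\lesssim r^{2-\beta-N}\int F(y)^2\int g_{r/\sqrt2}(x-y)\frac{\rho(x)}{g_r*\rho(x)}\,dx\,dy.
$$
The integral of $\rho/(g_r*\rho)$ over any cube of diameter $r$ is at most $e$. Hence the inner integral is $\lesssim1$, and \eqref{nt} follows.

\smallskip
\noindent{\bf Step 4: the term $I_2$.} Write $s=\sigma-m-l$. Using \eqref{dt}, $|v|\lesssim rn_-$, $|j|\le|u||\nabla u|$ and Cauchy-Schwarz, we find $|I_2|^2\lesssim J_1J_2$, where
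\begin{align*}
J_1&=\int\chi^2|\nabla u|^2\int_{-\infty}^S\int_0^\infty(wn_-)(\sigma)\,e^{-\gamma l}\delta(s)\,dl\,d\sigma\,dx,\\
J_2&=\int\chi^2\rho\int_{-\infty}^S\int_0^\infty(r^2wn_-)(\sigma)\,e^{3\gamma l}\Big(\delta\frac{|\partial_tn|^2}{n^2}\Big)(s)\,dl\,d\sigma\,dx.
\end{align*}
By \eqref{q} and \eqref{absorb}, $J_1\lesssim\mathcal Y$. Since $w$ decreases, $n'\le\beta n$ and $2-\beta=4\gamma$, we have
$$
(r^2wn_-)(\sigma)\le e^{-4\gamma(m+l)}(r^2wn)(s).
$$
With $\delta\le3$ and \eqref{nt}, this gives $J_2\lesssim e^{-4\gamma m}\int_{-\infty}^S(\mathcal A+\mathcal C)$. Therefore
$$
|I_2|\lesssim e^{-2\gamma m}\Big(\mathcal Y+\int_{-\infty}^S(\mathcal A+\mathcal C)\,d\sigma\Big).
$$
Add this to \eqref{I1}, take $m$ large in terms of $\kappa$, and apply \eqref{comm}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[\bf Proof of Proposition \ref{key} for $\alpha>\frac4{N-1}$]
Define
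$$
H=(1-\kappa)\psi x+\chi^2h,\qquad D=\int H\cdot j.
$$
By Lemma \ref{first}, $|D|\le CZ^{1/2}$, with $C$ depending only on $\kappa,L,R,M$. By Lemmas \ref{virial} and \ref{exist}, $\frac{dD}{dt}=\int\chi^2\partial_th\cdot j+\mathcal V[H]$.

We begin with the first line of \eqref{V}. As $\psi$ is radially nonincreasing, \eqref{hess} and \eqref{cut} bound its first term by
$$
2\int\Big(1-\kappa\psi-\chi^2\Omega-\tfrac\kappa2\chi^2\Gamma_S+O(R^{-1})\psi\Big)|\nabla u|^2.
$$
By Lemmas \ref{first} and \ref{second} and \eqref{cut}, the second term is at most
$$
C\eps_1\int\Omega|\nabla u|^2+O(R^{-1})\Big(1+\int\psi|\nabla u|^2\Big).
$$
The third term equals $2a\int(1-\kappa\psi)|x|^{-2}\rho+O(R^{-1})$. Hardy's inequality applied to $\sqrt\psi u$ gives, for some $c_a\in(0,1]$ depending only on $N$ and $a$,
$$
\int\psi\big(|\nabla u|^2+a|x|^{-2}\rho\big)\ge c_a\int\psi|\nabla u|^2-O(R^{-1}).
$$
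We add these bounds to Lemma \ref{time}. The terms containing $\Gamma_S$ cancel. Since $\Omega\le\chi^2\Omega+\psi$, we obtain, for $L$ and then $R$ large,
\begin{equation}\label{almost}
\frac{dD}{dt}\le4E+O(R^{-1})-\frac{c_a\kappa}2\int\Omega|\nabla u|^2-\int W\Pi,
\end{equation}
where we used $2K-4U=4E$ and set
$$
W=\alpha\dv H+2b\frac{x\cdot H}{|x|^2}-4.
$$

We have $W=W_0+\chi^2(\alpha\dv h-4)$, with
$$
W_0=(1-\kappa)(2B\psi+\alpha x\cdot\nabla\psi)-4\psi+O(R^{-1})\psi.
$$
Recall that $-x\cdot\nabla\psi\le\min\{\kappa,\psi\}$ and $2B-\alpha\ge(N-1)\alpha>4$. Hence, for $\kappa$ small and $R$ large,
\begin{equation}\label{W0}
W_0\gtrsim\psi\qquad\text{and}\qquad W_0\ge(2B-4)\psi-C\kappa.
\end{equation}
In particular, $W\ge-4\Omega$ everywhere, by \eqref{div}. On the set $\mathcal E=\{|x|>R\}\setminus\mathcal B$ we have $\Pi\le\kappa^2\G^2$. So Lemma \ref{second} gives
$$
-\int_{\mathcal E}W\Pi\lesssim\kappa^2\int\Omega|\nabla u|^2,
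$$
which is absorbed by the third term in \eqref{almost} when $\kappa$ is small.

Let $Z_0=L^{1/p_0}$ and $A=\max\{L,Z^{p_0}\}$. Since $I$ is compact, we can choose $S$ so that $L_S\ge A$ on $I$. This is the only parameter that depends on the solution, and no constant depends on it. Put $\mathcal F=\{|u|\le A\}\setminus\mathcal E$. By \eqref{high} and Lemma \ref{muck}, for $L$ and $R$ large,
\begin{equation}\label{final}
\frac{dD}{dt}\le4E+\kappa-\int_{\mathcal F}W\Pi\qquad\text{and}\qquad\int_{\R^N\setminus\mathcal F}\Pi\le\kappa Z.
\end{equation}
At almost every point of $\mathcal F$, either $\chi=0$ or Lemma \ref{conc} applies.

If $Z\le Z_0$, then $A=L$. By \eqref{W0} and Lemma \ref{conc}, $W\ge2B-4-2b\chi^2-C\kappa$ on $\mathcal F$. Thus \eqref{final} and \eqref{ident} give
$$
\frac{dD}{dt}\le2P+C_E\kappa Z+2b\int_{|x|>R}\Pi.
$$
This is at most $2P+\eta Z$, provided that $\kappa$ was chosen small in terms of $\eta$ and $E$, and $R$ is large (see \eqref{far}).

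If $Z>Z_0$, then $L+|u|\le2Z^{p_0}$ on $\mathcal F$. By \eqref{W0} and Lemma \ref{conc}, $W\ge c_\kappa/\log^6Z$ there. Moreover, $\int_{\mathcal F}\Pi\ge\frac12K-E-\kappa Z\gtrsim Z$ for $L$ large. Hence
$$
\frac{dD}{dt}\le4E+\kappa-\frac{c_\kappa Z}{\log^6Z}.
$$
As $c_\kappa$ does not depend on $L$, the right-hand side is at most $-\frac12c_\kappa Z/\log^6Z$ if $L$ was chosen large enough.
\end{proof}

\section{Blow-up and a priori bounds}\label{sec5}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Scaling preserves $M^\tau E$, $M^\tau K$ and $|I_{\max}|M^{-1/s_c}$, so we may assume $M=1$. By \eqref{GN},
$$
E\ge\tfrac12K-C_{GN}K^{B/2},
$$
and the right-hand side equals $E_*$ when $K=K_*$. Thus \eqref{hyp} and continuity imply $K[u(t)]>K_*$ on $I_{\max}$. By \eqref{ident},
$$
2P=-2B(E_*-E)-(B-2)(K-K_*)\le-2\eta Z
$$
for some $\eta=\eta(E)>0$. Apply Proposition \ref{key} with this $\eta$ on a compact interval $I\subset I_{\max}$. We obtain
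$$
D^+\le-cZ^{3/4}\le-c'(1+|D|^{3/2}),
$$
where $c'>0$ depends only on $E$. The function $\Xi(y)=\int_0^y(1+|s|^{3/2})^{-1}ds$ is bounded, and $(\Xi\circ D)^+\le-c'$. Hence $|I|\le2\|\Xi\|_{L^\infty}/c'$. Since $I$ is arbitrary, the same bound holds for $I_{\max}$.

Finally, if $u_0\ne0$ and $E\le0$, then \eqref{GN} gives $M^\tau K\ge(2C_{GN})^{-2/(B-2)}>K_*$, so \eqref{hyp} holds.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{apriori}]
Apply Proposition \ref{key} with $\eta=1$ on $[T-1,T+2]$. With constants depending only on $M$ and $E$, we get
\begin{equation}\label{last}
D^+\le C-\frac{cZ}{\log^6Z}\le C-c'|D|^{3/2}.
\end{equation}
Compare with the equation $\dot y=C-c'|y|^{3/2}$. There is $D_1=D_1(M,E)$ such that $D(t)<-D_1$ forces $D$ to be unbounded on $[t,t+1]$, while $D(t)>D_1$ forces it to be unbounded on $[t-1,t]$. As $D$ is continuous, it follows that $|D|\le D_1$ on $[T,T+1]$. Integrating the first inequality in \eqref{last} over this interval completes the proof.
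\end{proof}

\end{document}
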